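\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\dist}{dist}

\title{Strong convergence of the SYK model\\ to the $q$-Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that independent SYK models with $n$ fermions and interaction order $q_n$ converge strongly to a $q$-Gaussian family whenever $q_n^2/n\to\lambda\in(0,\infty]$: almost surely, the operator norm of every non-commutative polynomial converges. This holds for both parities of $q_n$, for couplings with slightly more than two moments, and for matrix coefficients whose size is doubly exponential in $q_n$. For the dynamical model the convergence is locally uniform in time. The range of $\lambda$ is optimal. For $\lambda=0$ strong convergence fails unless $q_n=1$ eventually, and for odd $q_n\to\infty$ the spectrum of the Gaussian model fills $[-\sqrt2,\sqrt2]$, although its limit distribution lives on $\pm1$.
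\end{abstract}

\section{Introduction}

The SYK Hamiltonian is a random linear combination of all products of $q_n$ out of $n$ Majorana fermions. If $q_n^2/n\to\lambda$, its eigenvalue distribution tends to the $q$-Gaussian law with $q=\pm e^{-2\lambda}$; see Feng, Tian and Wei \cite{FTW} and, for spin glasses, Erd\H{o}s and Schr\"oder \cite{ES}. Pluma and Speicher \cite[Theorem 3.1]{PS} proved that the expected mixed moments of independent copies tend to those of the $q$-Gaussian operators of \cite{BS}. They deduced that Brownian couplings lead to the $q$-Brownian motion. Liu and Shen \cite{LS} extended this to partially overlapping systems.

Moments of fixed order say nothing about a vanishing fraction of the eigenvalues, so they do not determine norms or spectra. For a single Hamiltonian of even order with Gaussian couplings, the largest eigenvalue was located only recently. Basu, Kothari and Midha \cite{BKM} did this for $1\ll q_n\ll\sqrt n$, and He \cite{He} did it for all even orders, including $q_n\asymp\sqrt n$. In several variables, strongly convergent matrix models for $q$-Gaussians were constructed by Caspers and Chen \cite{CC} for $|q|<\sqrt2-1$ and by Davis \cite{Dav} for $|q|<1$. Those models were built for the purpose. For related results on Kikuchi matrices see \cite{BKNPW}.

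We show that the SYK models themselves converge strongly. Theorem \ref{main} upgrades the theorem of Pluma and Speicher to almost sure convergence of the norms of all polynomials, in the whole range $|q|<1$ and under a weaker moment hypothesis. Thus the spectrum of, say, $i[H_1,H_2]$ has no outliers. The polynomial $P(x)=x$, with even $q_n$ and Gaussian couplings, gives back the edge theorem of \cite{He} for $\lambda>0$. The polynomials may have matrix coefficients of size up to $\exp(e^{q_n/40})$, far larger than the SYK matrices. Theorem \ref{boundary} shows that the assumption $\lambda>0$ is necessary and describes what happens without it.

As in \cite{BKM}, we split multiplication by a Hamiltonian $H_i$ into an annihilation part $A_i$ and a creation part $A_i^*$. As in \cite{CC}, we aim at the $q$-commutation relations up to a small error in norm. To control norms, the relations are needed on functions of the couplings of degree much larger than $n$. For $q_n\asymp\sqrt n$, however, the direct bound on the error is small only up to degree $o(\sqrt n)$. For one Hamiltonian it is enough to bound the positive part of the error, which He does by using orthogonal symmetry. We need the whole error. Our main new step is a recursion over subsets of the fermions, which controls it up to degree $e^{cq_n}$. A second step shows that the $q$-commutation relations are stable for every $|q|<1$, uniformly in the size of the coefficients. The questions that we leave open are listed in the final section.

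\section{Preliminaries}

\subsection{Notation}
We write $[n]=\{1,\dots,n\}$, $\Tr$ for the trace and $\tr$ for the normalized trace. The number $d$ of variables is fixed. A \emph{matrix polynomial} is a non-commutative polynomial $P=\sum_w B_w\otimes w$, where $w$ runs over words and $B_w\in M_D(\CC)$. A sequence of matrix polynomials is \emph{bounded} if the degrees and the norms $\|B_w\|$ are bounded. The sizes $D$ may grow.

On a graded Hilbert space $\K=\bigoplus_{k\ge0}\K_k$ we consider operators defined on finite sums of levels. We denote by $\|X\|_m$ the norm of the restriction of $X$ to $\K_{\le m}=\bigoplus_{k\le m}\K_k$, and likewise on $\CC^D\otimes\K$. An operator $A$ is \emph{lowering} if it maps each $\K_k$ boundedly into $\K_{k-1}$, where $\K_{-1}=0$. In that case put $\nu_k=\|A|_{\K_k}\|^2$, so that $\nu_0=0$ and $\nu_{k+1}=\|AA^*|_{\K_k}\|$. If $\|AA^*-\kappa A^*A-1\|_m\le\delta$, then for $k\le m$
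\begin{equation}\label{nu}
|\nu_{k+1}-1-\kappa\nu_k|\le\delta\quad\text{if }\kappa\ge0,
\qquad \nu_{k+1}\le1+\delta\quad\text{if }\kappa\le0 .
\end{equation}

\subsection{The SYK model}
Let $n$ be even. Let $\psi_1,\dots,\psi_n$ be selfadjoint matrices of size $2^{n/2}$ with $\psi_x\psi_y+\psi_y\psi_x=2\delta_{xy}$. Every nonempty product of distinct $\psi_x$ has trace zero. For $1\le q_n\le n/2$, let $I_n$ be the set of subsets of $[n]$ of size $q_n$, and put $N=|I_n|$. For $R=\{x_1<\dots<x_{q_n}\}$ the matrices $\Psi_R=\sqrt{-1}^{\,\lfloor q_n/2\rfloor}\psi_{x_1}\cdots\psi_{x_{q_n}}$ are selfadjoint and satisfy
\begin{equation}\label{psi}
\Psi_R^2=1,\qquad \Psi_R\Psi_Q=(-1)^{q_n+|R\cap Q|}\Psi_Q\Psi_R .
\end{equation}
We study
\[
H_i=\frac1{\sqrt N}\sum_{R\in I_n}J_{i,R}\Psi_R,\qquad i\in[d],
\]
where, for each $n$, the $J_{i,R}$ are independent real random variables with mean $0$ and variance $1$. Their laws may depend on $i$, $R$ and $n$. Nothing is assumed about the dependence between different $n$.

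Unless stated otherwise, the $q_n$ have a common parity and $q_n^2/n\to\lambda\in[0,\infty]$. The average commutation sign then converges \cite{ES,FTW}:
\begin{equation}\label{kappa}
\kappa_n:=\frac1{N^2}\sum_{R,Q\in I_n}(-1)^{q_n+|R\cap Q|}\longrightarrow q:=(-1)^{q_n}e^{-2\lambda}.
\end{equation}
Symmetrization and the matrix Khintchine inequality \cite{Tro} give, for independent centered real $Y_R$,
\begin{equation}\label{nck}
\E\Big\|\sum_RY_R\Psi_R\Big\|^2\le Cn\sum_R\E Y_R^2 .
\end{equation}

\subsection{Creation and annihilation parts}\label{parts}
Let $H_i$ act by multiplication on $\K=L^2(J)\otimes\CC^{2^{n/2}}$, where $L^2(J)$ consists of the square integrable functions of the couplings. We use two gradings. Below, $\iota$ stands for a pair $(i,R)$.

\emph{Bounded couplings}, $|J_\iota|\le L$. Let $\E_\iota$ integrate out $J_\iota$, and put $\pi_\iota=1-\E_\iota$. Let $\K_k$ be the eigenspace of $\sum_\iota\pi_\iota$ with eigenvalue $k$. The operator $b_\iota f=\E_\iota[J_\iota f]$ is lowering, and
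\[
J_\iota=b_\iota+b_\iota^*+\pi_\iota J_\iota\pi_\iota,\qquad
b_\iota b_\iota^*=1-\pi_\iota,\qquad 0\le b_\iota^*b_\iota\le\pi_\iota .
\]

\emph{Gaussian couplings.} Grade $\K$ by Wiener chaos and put $b_\iota=\partial/\partial J_\iota$. Then $J_\iota=b_\iota+b_\iota^*$ and $[b_\iota,b_\iota^*]=1$.

In both cases $\K_0$ consists of the constant vectors. We set
\[
a_{i,R}=b_{i,R}\otimes\Psi_R,\qquad \Delta_{i,R}=[b_{i,R},b_{i,R}^*],\qquad A_i=\frac1{\sqrt N}\sum_Ra_{i,R}.
\]
Operators belonging to different couplings commute on $L^2(J)$. Hence \eqref{psi} gives
\begin{equation}\label{twist}
a_{i,R}a_{j,Q}^*=(-1)^{q_n+|R\cap Q|}a_{j,Q}^*a_{i,R}+\delta_{ij}\delta_{RQ}\Delta_{i,R},
\qquad \Delta_{i,R}\le1 .
\end{equation}
In the bounded case we have $\pm\pi_\iota J_\iota\pi_\iota\otimes\Psi_R\le L\pi_\iota$ and $0\le1-\Delta_\iota\le2\pi_\iota$, and these operators preserve the levels. Therefore
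\begin{equation}\label{rest}
\|H_i-A_i-A_i^*\|_m\le\frac{Lm}{\sqrt N},\qquad
\Big\|1-\frac1N\sum_R\Delta_{i,R}\Big\|_m\le\frac{2m}N .
\end{equation}
In the Gaussian case both left hand sides vanish.

\subsection{$q$-Gaussian variables and $q$-Brownian motion}
Let $|q|<1$, with the convention $0^0=1$. Let $\F_k$ be $(\CC^d)^{\otimes k}$ with the inner product
\[
\la g_1\otimes\dots\otimes g_k,h_1\otimes\dots\otimes h_k\ra=\sum_{\sigma\in S_k}q^{\mathrm{inv}(\sigma)}\prod_r\la g_r,h_{\sigma(r)}\ra,
\]
which is strictly positive \cite{BS}. The $q$-Fock space is $\F=\bigoplus_k\F_k$, with $\F_0=\CC\Omega$. We write $E_r$ for the projection onto $\F_{\le r}$. Let $\ell_i^*$ be tensor multiplication from the left by the $i$-th basis vector of $\CC^d$. These operators are bounded, and
\begin{equation}\label{qccr}
\ell_i\ell_j^*-q\,\ell_j^*\ell_i=\delta_{ij}.
\end{equation}
The \emph{$q$-Gaussian family} is $s=(s_1,\dots,s_d)$, where $s_i=\ell_i+\ell_i^*$, with the state $\tau=\la\Omega,\,\cdot\,\Omega\ra$. The words in $s$ are linearly independent, as one sees by applying them to $\Omega$. The same construction over $L^2(\RR_+)$, applied to the vectors $1_{[0,t]}$, gives the \emph{$q$-Brownian motion} $S_q(t)$.

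Let $\mu_{j,l}:\F_j\otimes\F_l\to\F_{j+l}$ be concatenation. For an elementary tensor $h$ of length $j+l$ and $Y\subset[j+l]$, let $h_Y$ be the product of the factors with positions in $Y$. Put $c(Y)=|\{(y,z):y\in Y,\ z\notin Y,\ y<z\}|$. Splitting a permutation into a shuffle and an element of $S_j\times S_l$ gives
\begin{equation}\label{mu}
\mu_{j,l}^*h=\sum_{|Y|=l}q^{c(Y)}h_{Y^c}\otimes h_Y,\qquad
\|\mu_{j,l}\|^2\le C_q:=\prod_{r\ge1}(1-|q|^r)^{-1}.
\end{equation}
The bound is Bo\.zejko's \cite{Boz}. It holds because the spectral radius of $\mu_{j,l}\mu_{j,l}^*$ is at most $\sum_Y|q|^{c(Y)}\le C_q$.

\section{Norms for the multivariate and the dynamical model}

\begin{theorem}\label{main}
Suppose that $q_n^2/n\to\lambda\in(0,\infty]$, let $q$ be as in \eqref{kappa}, and assume
\begin{equation}\label{moment}
\sup_{n,i,R}\E\big[J_{i,R}^2\log^4(2+|J_{i,R}|)\big]<\infty .
\end{equation}
Then $H=(H_1,\dots,H_d)$ converges strongly to $s$. That is, almost surely, for every non-commutative polynomial $P$,
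\[
\tr P(H)\to\tau(P(s))\qquad\text{and}\qquad\|P(H)\|\to\|P(s)\| .
\]
More generally, let $P_n\neq0$ be deterministic matrix polynomials of bounded degree, with coefficients of size $D_n\le\exp(e^{q_n/40})$. Then
\begin{equation}\label{ratio}
\lim_{n\to\infty}\frac{\|P_n(H)\|}{\|P_n(s)\|}=1\qquad\text{almost surely.}
\end{equation}
\end{theorem}

In particular, for selfadjoint $P$ the spectrum of $P(H)$ converges almost surely to that of $P(s)$ in Hausdorff distance.

\begin{corollary}\label{process}
Let $\lambda\in(0,\infty]$ and $H(t)=N^{-1/2}\sum_RJ_R(t)\Psi_R$, with independent standard Brownian motions $J_R$. For every polynomial $P$ and every $T>0$, almost surely,
\[
\sup_{t_1,\dots,t_d\in[0,T]}\Big|\,\|P(H(t_1),\dots,H(t_d))\|-\|P(S_q(t_1),\dots,S_q(t_d))\|\,\Big|\to0 .
\]
\end{corollary}

The theorem rests on two lemmas, which are proved in Section \ref{lemmas}. The first is non-asymptotic and holds for every interaction order.

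\begin{lemma}\label{relations}
In either setting of Section \ref{parts}, for all $1\le q_n\le n/2$, all $m$ and all $i,j$,
\[
\big\|A_iA_j^*-\kappa_nA_j^*A_i-\delta_{ij}\big\|_m\le\frac{72}{\sqrt{q_n}}+18\,q_n^{3/2}e^{-q_n/24}\,\frac mn+\frac{2m}N .
\]
\end{lemma}

In the second lemma, polynomials are in $d$ variables and their adjoints.

\begin{lemma}\label{stable}
Let $|q|<1$.
\begin{itemize}
\item[i)] For each $n$ let $A_1,\dots,A_d$ be lowering operators on a graded Hilbert space. Suppose that $m_n\to\infty$ and $\|A_iA_j^*-qA_j^*A_i-\delta_{ij}\|_{2m_n}\to0$ for all $i,j$. Then every bounded sequence of matrix polynomials satisfies
\[
\|P_n(A)\|_{m_n}\le\|P_n(\ell)\|+o(1).
\]
\item[ii)] For all $k$ and $\eta>0$ there is an $r$ such that $\|P(\ell)\|\le(1+\eta)\|E_rP(\ell)E_r\|$ for all matrix polynomials $P$ of degree at most $k$, with coefficients of any size.
\end{itemize}
\end{lemma}

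\begin{proof}[Proof of Theorem \ref{main}]
Let $k\ge1$ bound the degrees, and normalize $\|P_n(s)\|=1$. The words in $s$ are linearly independent and linear functionals are completely bounded, so the sequence $P_n$ is bounded. Since $\lambda>0$, we have $q_n\ge c\sqrt n$ and $\log N\ge c\sqrt n\log n$. Also $N\ge2^{q_n}$.

\emph{Truncation.} For each coupling $J$, let $J'$ be the centered version of $J1_{|J|\le N^{1/4}}$, and put $\tilde J=J'/\|J'\|_{L^2}$. By \eqref{moment},
\[
\E(J-\tilde J)^2\le4\,\E(J-J')^2\le4\,\E\big[J^21_{|J|>N^{1/4}}\big]\le\frac C{\log^4N}.
\]
Let $\tilde H_i$ be the model with couplings $\tilde J$. Then \eqref{nck} gives $\E\|H_i-\tilde H_i\|^2\le C/(n\log^4n)$. This is summable, so $\|H_i-\tilde H_i\|\to0$ almost surely. The theorem for $\tilde H$ includes the boundedness of $\|\tilde H_i\|$, and therefore implies the theorem for $H$. So we may assume that the couplings are bounded by $L=4N^{1/4}$.

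\emph{Upper bound.} Put $m_n=\lfloor e^{q_n/30}\rfloor$. Then
\begin{equation}\label{scales}
\frac{n+\log D_n}{m_n}\to0,\qquad m_n\le e^{q_n/30},\qquad\frac{Lm_n}{\sqrt N}\to0 .
\end{equation}
The error in Lemma \ref{relations} at level $2m_n$ tends to zero. By \eqref{nu} and $|q|<1$, the norms $\|A_i\|_{2m_n}$ and $\|A_i^*\|_{2m_n}$ stay bounded. We may thus replace $\kappa_n$ by $q$, and Lemma \ref{stable}\,i) applies. Together with \eqref{rest}, it shows that $X=P_n(H)$ satisfies $\|X^*X\|_{m_n}\le1+o(1)$.

Multiplication by $X^*X$ raises the level by at most $2k$. Let $t=\lfloor m_n/(2k)\rfloor$, and let $e$ run through an orthonormal basis of $\CC^{D_n}\otimes\K_0$. Then
\begin{equation}\label{trace}
\E\|X\|^{2t}\le\E\Tr(X^*X)^t=\sum_e\la e,(X^*X)^te\ra\le D_n2^{n/2}\,\|X^*X\|_{m_n}^t .
\end{equation}
By \eqref{scales} the right hand side is $(1+o(1))^t$. Markov's inequality and the Borel--Cantelli lemma give $\limsup\|P_n(H)\|\le1$ almost surely.

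\emph{Traces.} Let $w$ be a word of length $p$. On constant vectors we may replace $w(H)$ by $w(A+A^*)$, and then use the approximate relations to move all $A_i$ to the right of all $A_j^*$. The total error is $o(1)$. As $A_i$ kills $\K_0$, only the constant term contributes to $\E\tr w(H)$. The same computation with \eqref{qccr} evaluates $\tau(w(s))$. Hence $\E\tr w(H)\to\tau(w(s))$.

The variance of $\tr w(H)$ is at most
\[
N^{-p}\sum_{\alpha,\beta:[p]\to I_n}|\mathrm{Cov}(J_\alpha,J_\beta)|\,|\tr\Psi_\alpha|,
\]
where $J_\alpha$ and $\Psi_\alpha$ denote the products along $w$. A term vanishes unless every coupling in $J_\alpha J_\beta$ occurs at least twice. There are $O(N^r)$ such terms with $r$ distinct couplings, and each is at most $2L^{2p-2r}$. So the terms with $r<p$ contribute $O(L^2/N)$. If $r=p$ and the covariance is nonzero, some coupling occurs exactly once in $J_\alpha$. The condition $\tr\Psi_\alpha\ne0$ then determines its index set from the others. So these terms contribute $O(1/N)$. The variances are summable, and $\tr w(H)\to\tau(w(s))$ almost surely.

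\emph{Lower bound.} Fix $\eta>0$ and take $r$ from Lemma \ref{stable}\,ii). Define
\[
V_n:\F_{\le r}\to L^2(M_{2^{n/2}}(\CC),\tr),\qquad V_n(f(s)\Omega)=f(H)\quad(\deg f\le r),
\]
and let matrices act on the target by left multiplication. The space $\F_{\le r}$ has finite dimension. So the convergence of traces gives $V_n^*w(H)V_n\to E_rw(s)E_r$ in norm for every word $w$. In particular $\|V_n\|\to1$. Since $P_n$ is bounded,
\[
\|V_n\|^2\,\|P_n(H)\|\ge\|E_rP_n(s)E_r\|-o(1)\ge(1+\eta)^{-1}-o(1).
\]
This proves \eqref{ratio}. The assertion for all scalar polynomials at once follows by considering those with rational coefficients.
\end{proof}

\begin{proof}[Proof of Corollary \ref{process}]
Divide $[0,T]$ into intervals of equal length $h$. Theorem \ref{main}, applied to the normalized increments, gives convergence at all tuples of grid points. Put $C=\|s_1\|+1$. The theorem holds in particular when the models for different $n$ are independent. Hence the second Borel--Cantelli lemma yields $\sum_n\prob(\|H(h)\|>C\sqrt h)<\infty$. By L\'evy's maximal inequality,
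\[
\prob\Big(\sup_{0\le u\le h}\|H(t+u)-H(t)\|>C\sqrt h\Big)\le2\,\prob\big(\|H(h)\|>C\sqrt h\big).
\]
Also $\|S_q(t+u)-S_q(t)\|\le C\sqrt u$. So the upper limit of the supremum in the corollary is almost surely $O(\sqrt h)$. Let $h\to0$.
\end{proof}

\begin{remark}
After the truncation we used only that some $m_n$ satisfies \eqref{scales}. Strong convergence therefore also holds for the sparse model in which each $\Psi_R$ is kept independently with probability $M_n/N$ and given a symmetric coefficient $\pm M_n^{-1/2}$, as soon as $M_n/n^2\to\infty$.
\end{remark}

\section{The boundary case $\lambda=0$}

For $\lambda=0$ the limit in \cite{PS} has $q=\pm1$. If $q=1$, the limit variables are unbounded, so strong convergence is impossible. If $q=-1$, they are Clifford generators, with spectrum $\{\pm1\}$. For $q_n=1$ the convergence is then strong, because the $H_i$ satisfy Clifford relations whose Gram matrix tends to the identity. Part i) of the next theorem, which applies along subsequences as well, shows that this is the only such case.

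\begin{theorem}\label{boundary}
Let the couplings be Gaussian and let $q_n^2/n\to0$. The following statements hold almost surely.
\begin{itemize}
\item[i)] If $q_n\ge3$, then $\dist(0,\spec H_1)\to0$.
\item[ii)] If the $q_n$ are odd and $q_n\to\infty$, then $\spec H_1\to[-\sqrt2,\sqrt2]$ in Hausdorff distance.
\item[iii)] If the $q_n$ are even and $q_n\to\infty$, then for every non-commutative polynomial $P$
\[
\Big\|P\Big(\frac{q_n}{\sqrt{2n}}H_1,\dots,\frac{q_n}{\sqrt{2n}}H_d\Big)\Big\|\to\max\big\{|P(x)|:x\in\RR^d,\ x_1^2+\dots+x_d^2\le1\big\}.
\]
\end{itemize}
\end{theorem}

For $P(x)=x_1$, part iii) is the edge asymptotics of \cite{BKM,He}. We need the following bound on the commutation index. For even order, bounds of this kind go back to \cite{HO,ACKK}. The proof is in Section \ref{lemmas}.

\begin{lemma}\label{lip}
If $3\le q_n\le n/2$, then $\|N^{-1/2}\sum_Ry_R\Psi_R\|\le\frac6n\big(\sum_Ry_R^2\big)^{1/2}$ for all real $y_R$.
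\end{lemma}

\begin{proof}[Proof of Theorem \ref{boundary}]
i) We combine a topological fact with the net argument from Milman's proof of Dvoretzky's theorem. By a theorem of Adams, Lax and Phillips \cite{ALP}, any $n+2$ Hermitian matrices of size $2^{n/2}$ have a nontrivial real linear combination which is singular.

Let $f(H)=\dist(0,\spec H)$, and let $\gamma_n$ be a median of $f(H_1)$. By Lemma \ref{lip} and Gaussian concentration,
\begin{equation}\label{conc1}
\prob(|f(H_1)-\gamma_n|>\eta)\le2e^{-\eta^2n^2/72}.
\end{equation}
Take $n+2$ independent copies of the model. For a unit vector $v\in\RR^{n+2}$, the matrix $H_v=\sum v_iH_i$ has the law of $H_1$. The unit sphere has an $n^{-3}$-net with $e^{O(n\log n)}$ points, and $\E\sum_i\|H_i\|=O(n^{3/2})$ by \eqref{nck}. So, with probability tending to one, $|f(H_v)-\gamma_n|\le2\eta$ for all unit vectors $v$. Some $H_v$ is singular, whence $\gamma_n\le2\eta$ for large $n$. Now \eqref{conc1} proves i).

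\emph{A limit representation.} For ii) and iii) put $m_n=nq_n$. The error in Lemma \ref{relations} at level $2m_n$ tends to zero. For independent uniform $R,Q\in I_n$, the size $Z=|R\cap Q|$ satisfies $\E Z=q_n^2/n$ and $\E Z(Z-1)\le(q_n^2/n)^2$. Hence $1-|\kappa_n|\sim2q_n^2/n$. Put $c_n=1$ in the odd case and $c_n=\sqrt{1-\kappa_n}$ in the even case. By \eqref{nu}, the operators $c_nA_i$ and $c_nA_i^*$ are bounded in $\|\cdot\|_{2m_n}$.

Fix a free ultrafilter $\omega$. In the ultraproduct of the spaces $\K$, take the closed span of the bounded sequences $\xi_n\in\K_{\le m_n+j}$, where $j$ is arbitrary but independent of $n$. On this space $c_nA_i$ and $c_nA_i^*$ define bounded operators $a_i$ and $a_i^*$. With $x_i=a_i+a_i^*$ and $X=P(c_nH)$ we have
\[
\|P(x)\|=\sup_j\lim_\omega\|X\|_{m_n+j}.
\]
Let $\gamma_n$ now be a median of the random variable $\|X\|$. We claim that, for every $\eta>0$,
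\begin{equation}\label{transfer}
\prob\big(\big|\|X\|-\gamma_n\big|>\eta\big)\le Ce^{-cn^2},\qquad\lim_\omega\gamma_n=\|P(x)\| .
\end{equation}
Since $m_n/n\to\infty$, the estimate \eqref{trace} gives $\lim_\omega\gamma_n\le\|P(x)\|$. It also shows that $\E\|c_nH_i\|$ is bounded. By Lemma \ref{lip}, we have $\max_i\|c_nH_i\|\le C$ outside an event of probability $Ce^{-cn^2}$. On the set where this holds, $\|X\|$ is an $O(1/n)$-Lipschitz function of the couplings. Gaussian concentration for a Lipschitz extension gives the first claim.

It remains to bound $\gamma_n$ from below; a transfer of this kind also occurs in \cite{BKM}. Let $\mathcal E$ be the event in \eqref{transfer}, and let $\xi\in\K_{\le m_n+j}$ be a unit vector. Then $X\xi$ is a Gaussian polynomial of degree $O(m_n)$ with values in a Hilbert space. By H\"older's inequality and hypercontractivity,
\[
\|X\xi\|_{L^2}\le\gamma_n+\eta+\prob(\mathcal E)^{1/4}\|X\xi\|_{L^4}
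\le\gamma_n+\eta+\prob(\mathcal E)^{1/4}e^{O(m_n)}\|X\xi\|_{L^2}.
\]
As $m_n=o(n^2)$, this completes the proof of \eqref{transfer}. Consequently, if $\|P(x)\|$ does not depend on $\omega$, it is the almost sure limit of $\|X\|$.

The space $L^2(J)$ is the symmetric Fock space over $\CC^d\otimes\ell^2(I_n)$, and second quantization preserves its levels. So, for every $U\in U(d)$, the tuple $(\sum_jU_{ij}a_j)_i$ is unitarily equivalent to $(a_i)_i$.

ii) Write $a=a_1$ and $x=x_1$. Lemma \ref{relations} gives $aa^*+a^*a=1$. Hence $z=2a^2$ commutes with $a^*$ and is normal. Moreover
\[
z^*z=4\big(a^*a-(a^*a)^2\big)\le1,\qquad x^2=1+\operatorname{Re}z .
\]
The spectrum of $z$ is invariant under rotations, so $\spec(x^2)=[1-\|z\|,1+\|z\|]$. By i) and \eqref{transfer} we have $\|3-x^2\|\ge3$, which forces $\|z\|=1$. The spectrum of $x$ is symmetric, so it equals $[-\sqrt2,\sqrt2]$. Convergence of the norms of all polynomials gives Hausdorff convergence of the spectra.

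iii) Here Lemma \ref{relations} gives $a_ia_j^*=a_j^*a_i$. By Fuglede's theorem the $a_i$ are commuting normal operators. By \eqref{nu} we have $c_n^2\nu_k=(1+o(1))(1-\kappa_n^k)$, uniformly in $k\le2m_n$. Since $\kappa_n^{m_n}\to0$, it follows that $\|a_1\|=1$. The joint spectrum of the $a_i$ is $U(d)$-invariant. It therefore lies in the unit ball of $\CC^d$ and contains the unit sphere. So the joint spectrum of $x/2=\operatorname{Re}a$ is the unit ball of $\RR^d$. Finally, $c_n/2\sim q_n/\sqrt{2n}$.
\end{proof}

\section{Proof of the lemmas}\label{lemmas}

\begin{proof}[Proof of Lemma \ref{relations}]
If Hermitian matrices satisfy $\pm G\le B$, then $G=B^{1/2}CB^{1/2}$ with a Hermitian contraction $C$. Hence the inequality passes to tensor powers, and
\begin{equation}\label{cs}
|\la\zeta,G\zeta'\ra|\le\tfrac12\la\zeta,B\zeta\ra+\tfrac12\la\zeta',B\zeta'\ra ,
\end{equation}
also for vectors with entries in a Hilbert space.

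Fix $i$ and write $a_R=a_{i,R}$. Put $a_R=0$ and $\Delta_R=0$ for all subsets $R\subset[n]$ outside $I_n$. Then \eqref{twist} holds for all subsets. For a real symmetric matrix $W$ on $\ell^2(2^{[n]})=(\CC^2)^{\otimes n}$ define
\[
\Gamma(W)=\sum_{R,Q\subset[n]}W(Q,R)\,a_Q^*a_R .
\]
This operator preserves the levels. It depends only on the $I_n\times I_n$ corner of $W$, and it is positive when that corner is positive semidefinite.

\emph{Step 1: one fermion.} Let $\theta=q_n/n\le\frac12$ and $u=(u_0,u_1)=(\sqrt{1-\theta},\sqrt\theta)$. Let $\Pi$ be the projection onto $u$. Define $2\times2$ matrices by
\[
G(r,r')=(-1)^{rr'}u_ru_{r'}\quad(r,r'\in\{0,1\}),\qquad B=\alpha\Pi+\beta1,
\]
where $\alpha=(1-\theta)(1-2\theta)$ and $\beta=3\theta(1-\theta)$. These numbers are nonnegative, and $\alpha+\beta=1-\theta^2$. Put $g=2\theta^{3/2}(1-\theta)^{1/2}$. In the basis $u$, $(-u_1,u_0)$ we have
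\[
B-G=\begin{pmatrix}\theta^2&g\\ g&5\theta(1-\theta)\end{pmatrix},\qquad
B+G=\begin{pmatrix}2-3\theta^2&-g\\ -g&\theta(1-\theta)\end{pmatrix}.
\]
The determinants are $\theta^3(1-\theta)$ and $\theta(1-\theta)(2-7\theta^2)$, and both are positive. Hence $\pm G\le B$.

\emph{Step 2: the recursion.} For $\Lambda\subset[n]$ let $\Pi_\Lambda=\Pi^{\otimes\Lambda}\otimes1^{\otimes\Lambda^c}$. Define $\rho_0=1$ and $\rho_{l+1}=\alpha\rho_l+\beta$. We claim that, for all $\Lambda$ and $m$,
\begin{equation}\label{key}
\|\Gamma(\Pi_\Lambda)\|_m\le\sum_{l=0}^{m-1}\rho_l^{|\Lambda|}.
\end{equation}
We use induction on $m$. For $m=0$ both sides vanish. For $S\subset\Lambda^c$ put
\[
c_S=\sum_{U\subset\Lambda}u^{\otimes\Lambda}(U)\,a_{U\cup S},\qquad\text{so that}\qquad\Gamma(\Pi_\Lambda)=\sum_Sc_S^*c_S .
\]
The column $(c_S)_S$ has the same norm as its adjoint. So the left hand side of \eqref{key} is the supremum of $\|\sum_Sc_S^*\xi_S\|^2$ over $\xi_S\in\K_{\le m-1}$ with $\sum_S\|\xi_S\|^2=1$. Introduce the vectors
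\[
\zeta_{S,S'}=(a_{U\cup S'}\,\xi_S)_{U\subset\Lambda}\in\ell^2(2^\Lambda)\otimes\K .
\]
Expand the square and apply \eqref{twist}. The terms with $\Delta$ contribute at most $1$, because $u^{\otimes\Lambda}$ is a unit vector. The remaining terms give
\[
\sum_{S,S'}(-1)^{q_n+|S\cap S'|}\big\la\zeta_{S,S'},G^{\otimes\Lambda}\zeta_{S',S}\big\ra .
\]
By Step 1 and \eqref{cs}, the modulus of this sum is at most
\[
\sum_{S,S'}\big\la\zeta_{S,S'},B^{\otimes\Lambda}\zeta_{S,S'}\big\ra
=\sum_S\big\la\xi_S,\Gamma(B^{\otimes\Lambda}\otimes1^{\otimes\Lambda^c})\,\xi_S\big\ra .
\]
Now $B^{\otimes\Lambda}\otimes1^{\otimes\Lambda^c}=\sum_{\Lambda'\subset\Lambda}\alpha^{|\Lambda'|}\beta^{|\Lambda\setminus\Lambda'|}\Pi_{\Lambda'}$. The induction hypothesis and the binomial theorem yield
\[
\|\Gamma(\Pi_\Lambda)\|_m\le1+\sum_{l=0}^{m-2}(\alpha\rho_l+\beta)^{|\Lambda|},
\]
which is \eqref{key}.

We apply this to $\tilde B=\frac12(1+B)=\frac\alpha2\Pi+\frac{1+\beta}2\,1$. Expanding $\tilde B^{\otimes n}$ in the same way gives
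\[
\|\Gamma(\tilde B^{\otimes n})\|_m\le\sum_{l=1}^m\Big(\frac{1+\rho_l}2\Big)^n\le\sum_{l=1}^me^{-n(1-\rho_l)/2}.
\]
We have $1-\rho_l=\theta^2(1+\alpha+\dots+\alpha^{l-1})$. Moreover $\alpha^r\ge1-3\theta r\ge\frac12$ for $r\le1/(6\theta)$. Thus $1-\rho_l\ge\frac{\theta^2}2\min\big(l,\frac1{6\theta}\big)$, and
\begin{equation}\label{noise}
\|\Gamma(\tilde B^{\otimes n})\|_m\le\sum_{l=1}^m\big(e^{-lq_n^2/(4n)}+e^{-q_n/24}\big)\le\frac{4n}{q_n^2}+me^{-q_n/24}.
\end{equation}

\emph{Step 3: the centered sign matrix.} On $\ell^2(I_n)$ consider
\[
F(Q,R)=\frac1N\big((-1)^{q_n+|R\cap Q|}-\kappa_n\big).
\]
Let $b=N\theta^{q_n}(1-\theta)^{n-q_n}$. Stirling's formula gives $b\ge1/(3\sqrt{q_n})$. We claim that
\begin{equation}\label{dom}
|\la f,Ff\ra|\le\frac{6\theta}b\,\la f,\tilde B^{\otimes n}f\ra\qquad(f\in\ell^2(I_n)),
\end{equation}
where $f$ is extended by zero. Write $f=f_0+f_1$, where $f_0$ is constant on $I_n$ and $f_1$ has sum zero. By permutation invariance, $Ff_0=0$ and $\la f_1,\tilde B^{\otimes n}f_0\ra=0$. So it is enough to treat $f_1$. For $R,Q\in I_n$ we have $G^{\otimes n}(Q,R)=\frac bN(-1)^{|R\cap Q|}$. Hence
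\[
b\,|\la f_1,Ff_1\ra|=|\la f_1,G^{\otimes n}f_1\ra|\le\la f_1,B^{\otimes n}f_1\ra .
\]
The matrices $B\le\tilde B$ are diagonal in the basis of Step 1. Their second eigenvalues satisfy $\beta\le6\theta\cdot\frac{1+\beta}2$. Therefore $B^{\otimes n}\le6\theta\tilde B^{\otimes n}$ on the orthogonal complement of $u^{\otimes n}$. This complement contains $f_1$, and \eqref{dom} follows.

\emph{Step 4: conclusion.} By \eqref{twist},
\[
A_iA_j^*-\kappa_nA_j^*A_i-\delta_{ij}=\sum_{R,Q\in I_n}F(Q,R)\,a_{j,Q}^*a_{i,R}-\delta_{ij}\Big(1-\frac1N\sum_R\Delta_{i,R}\Big).
\]
Both terms preserve the levels, and the second is bounded in \eqref{rest}. For the first, take unit vectors $\xi,\xi'\in\K_{\le m}$. By \eqref{dom} we can apply \eqref{cs} to $F$ and the vectors $(a_{j,Q}\xi)_Q$ and $(a_{i,R}\xi')_R$. Using \eqref{noise} for both $i$ and $j$, we obtain the bound
\[
18\,\theta\sqrt{q_n}\Big(\frac{4n}{q_n^2}+me^{-q_n/24}\Big)=\frac{72}{\sqrt{q_n}}+18\,q_n^{3/2}e^{-q_n/24}\,\frac mn .\qedhere
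\]
\end{proof}

For Lemma \ref{stable} we prove an inequality of Haagerup type and apply it to high powers. In the Fock representation such inequalities are due to Bo\.zejko \cite{Boz} and Nou \cite{Nou}. Step 1 below is a variant of the estimates for projections onto Wick words by Avsec \cite{Avs} and Wasilewski \cite{Was}. The use of high powers for strong convergence of $q$-Gaussians appears in Miyagawa \cite{Miy}. Step 2 makes the argument independent of the representation.

\begin{proof}[Proof of Lemma \ref{stable}]
For $h\in\F_u$ define $A^*(h)$ linearly, by sending the basis tensor with indices $i_1,\dots,i_u$ to $A_{i_1}^*\cdots A_{i_u}^*$. Let $A(h)$ be its adjoint, and put
\[
T_u:\F_u\otimes\K\to\K,\qquad T_u(h\otimes\xi)=A^*(h)\xi .
\]
Then $T_u^*\xi=\sum_ee\otimes A(e)\xi$, where $e$ runs through an orthonormal basis of $\F_u$.

The relations \eqref{qccr} bring every matrix polynomial $P$ of degree at most $k$ into the normally ordered form
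\begin{equation}\label{normal}
\sum_{u+v\le k}T_u(M_{u,v}\otimes1)T_v^*,\qquad M_{u,v}:\CC^D\otimes\F_v\to\CC^D\otimes\F_u .
\end{equation}
Identity operators on $\CC^D$ are suppressed. For $A=\ell$ this expression equals $P(\ell)$. Under the hypothesis of i), the $A_i$ and $A_i^*$ are bounded in $\|\cdot\|_{2m_n}$ by \eqref{nu}. So each fixed word differs from its normally ordered form by $o(1)$ in $\|\cdot\|_{m_n}$. The same is then true for every bounded sequence $P_n$.

\emph{Step 1: the coefficients.} We show that
\begin{equation}\label{coeff}
\|M_{u,v}\|\le C\|E_kP(\ell)E_k\|,
\end{equation}
where $C$ depends only on $q$. By \eqref{normal}, the block of $P(\ell)$ from level $v$ to level $u$ is
\begin{equation}\label{blocks}
P_{u,v}=\sum_{j\le\min(u,v)}\mu_{u-j,j}\,(M_{u-j,v-j}\otimes1_{\F_j})\,\mu_{v-j,j}^* .
\end{equation}
Let $\Sigma_l$ be $(-1)^lq^{l(l-1)/2}$ times the reversal of the tensor factors of $\F_l$. The reversal is unitary. For $r\ge1$ we have
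\begin{equation}\label{antipode}
\sum_{j+l=r}\mu_{j,l}(1\otimes\Sigma_l)\mu_{j,l}^*=0 .
\end{equation}
This is the antipode identity of the braided tensor algebra. To check it, note that $c(Y)+\binom{|Y|}2=\sum_{y\in Y}(r-y)$. By \eqref{mu}, the left hand side sends an elementary tensor $h$ to
\[
\sum_{Y\subset[r]}(-1)^{|Y|}q^{\sum_{y\in Y}(r-y)}\,h_{Y^c}\otimes\mathrm{rev}(h_Y).
\]
Adding the element $r$ to a set $Y\subset[r-1]$ changes the sign and nothing else, so the sum vanishes.

By \eqref{blocks}, \eqref{antipode} and the associativity of concatenation,
\[
M_{u,v}=\sum_{l\le\min(u,v)}\mu_{u-l,l}\,(P_{u-l,v-l}\otimes\Sigma_l)\,\mu_{v-l,l}^* .
\]
This gives \eqref{coeff} with $C=C_q\sum_{l\ge0}|q|^{l(l-1)/2}$.

We can now prove ii). For $A=\ell$ we have $\|T_u\|^2\le C_q$ by \eqref{mu}. Hence $\|P(\ell)\|\le C(k+1)^2\|E_kP(\ell)E_k\|$. Applying this to $(P^*P)^t$ gives
\[
\|P(\ell)\|^{2t}\le C(2kt+1)^2\,\|E_{4kt}P(\ell)E_{4kt}\|^{2t}.
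\]
Take $t$ large and $r=4kt$.

\emph{Step 2: the operators $T_u$.} In the setting of i), put $r_u=\limsup_n\|T_u^*\|_{m_n}^2$. Each $r_u$ is finite. We show that $\sup_ur_u<\infty$.

For elementary tensors $h,h'$ of length $u$, normal ordering gives the $q$-Wick formula
\[
A(h)A^*(h')=\sum_{l=0}^uq^{l^2}\sum_{|Y|=|Y'|=l}q^{c(Y)+c(Y')}\la h_{Y^c},h'_{Y'^c}\ra\,A^*(h'_{Y'})A(h_Y),
\]
up to $o(1)$ in $\|\cdot\|_{m_n}$. Here $Y$ and $Y'$ mark the uncontracted letters. Their crossings with contractions give $q^{c(Y)+c(Y')}$. The crossings among contractions give the inner product of $\F_{u-l}$. Moving the $l$ remaining annihilators past the $l$ remaining creators gives $q^{l^2}$.

Let $\zeta\in\F_u\otimes\K_{\le m_n}$ be a unit vector. Write $(\mu_{u-l,l}^*\otimes1)\zeta=\sum_{g,e}g\otimes e\otimes\zeta^l_{g,e}$, with $g$ and $e$ running through orthonormal bases of $\F_{u-l}$ and $\F_l$. By \eqref{mu}, the Wick formula says that, uniformly in $\zeta$,
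\[
\|T_u\zeta\|^2=\sum_{l=0}^uq^{l^2}\sum_{g,e,e'}\big\la A(e')\zeta^l_{g,e},A(e)\zeta^l_{g,e'}\big\ra+o(1).
\]
By Cauchy--Schwarz, the modulus of the inner sum is at most
\[
\sum_{g,e,e'}\|A(e')\zeta^l_{g,e}\|^2=\sum_{g,e}\|T_l^*\zeta^l_{g,e}\|^2\le C_q\|T_l^*\|_{m_n}^2 .
\]
Since $T_u^*$ maps $\K_{\le m_n}$ into $\F_u\otimes\K_{\le m_n}$, we conclude that
\[
r_u\le C_q\sum_{l=0}^u|q|^{l^2}r_l .
\]
Choose $l_0$ with $C_q\sum_{l>l_0}|q|^{l^2}\le\frac12$. Then $\max_{v\le u}r_v\le C_q\sum_{l\le l_0}r_l+\frac12\max_{v\le u}r_v$ for every $u$. So the $r_u$ are bounded.

\emph{Step 3: high powers.} Let $P_n$ be bounded, of degree at most $k$. By \eqref{normal}, \eqref{coeff} and Step 2,
\[
|\la\xi,P_n(A)\xi\ra|\le C(k+1)^2\|P_n(\ell)\|+o(1),
\]
uniformly over unit vectors $\xi$ of level at most $m_n$. The constant $C$ depends neither on $k$ nor on the polynomials. Apply this to $(P_n^*P_n)^t$, where $t$ is a fixed power of $2$. Repeated use of Cauchy--Schwarz gives
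\[
\|P_n(A)\xi\|^{2t}\le\la\xi,(P_n^*P_n)^t(A)\,\xi\ra\le C(2kt+1)^2\|P_n(\ell)\|^{2t}+o(1).
\]
Take $2t$-th roots, let $n\to\infty$, and then let $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lip}]
Let $v$ be a unit vector and $z_R=\la v,\Psi_Rv\ra$. By Cauchy--Schwarz it suffices to show that the average of $z_R^2$ over $I_n$ is at most $36/n^2$. We prove this for the average over the sets $R$ containing a fixed set $S$ of size $q_n-3$; averaging over $S$ then finishes the proof. These sets correspond to triples in a set of size $n'=n-q_n+3$, and we index by the triples. By \eqref{psi}, $\Psi_R$ and $\Psi_Q$ anticommute if their triples share $0$ or $2$ points. In that case $w_R=z_R\Psi_Rv$ and $w_Q$ are orthogonal for the real inner product.

Put $t=\sum_Rz_R^2$ and $\sigma=\sum_{|R\cap Q|=1}\operatorname{Re}\la w_R,w_Q\ra$. Since $\la v,\sum_Rw_R\ra=t$, we have $t^2\le\|\sum_Rw_R\|^2=t+\sigma$. Let $w_x=\sum_{R\ni x}w_R$, and let $w_{xy}=\sum_{R\ni x,y}w_R$ for $x\ne y$. Then $2w_x=\sum_{y\ne x}w_{xy}$, so
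\[
t^2\le3t+\sigma=\sum_x\|w_x\|^2\le\frac{n'}4\sum_{x\ne y}\|w_{xy}\|^2=\frac{3n'}2\,t .
\]
Hence $t/\binom{n'}3\le9/((n'-1)(n'-2))\le36/n^2$.
\end{proof}

\section{On the remaining hypotheses}

Theorem \ref{boundary} shows that the range of $\lambda$ in Theorem \ref{main} is exact. The other two hypotheses cannot be dropped either, but we have not found their exact thresholds.

Finite variance alone does not give almost sure convergence. Let $q_n\sim\sqrt n$, and take the models for different $n$ to be independent. Let the couplings have a symmetric law of variance one with $\prob(|J|>t)\sim ct^{-2}(\log t)^{-3/2}$. We have $\|H_1\|\ge\max_R|J_{1,R}|/\sqrt N$. The right hand side exceeds any given constant with probability of order $(\log N)^{-3/2}$, which is not summable. Hence $\limsup\|H_1\|=\infty$ almost surely. We do not know the best power of the logarithm in \eqref{moment}, nor whether a fixed law of finite variance suffices for convergence in probability.

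A doubly exponential bound on $D_n$ is also needed, by an argument of the type used by Pisier \cite{Pis}. Take couplings $\pm1$ and put $C=\|s_1\|+1$. Let $B_i$ be the direct sum of the complex conjugates $\overline{H_i}$ over all choices of signs with $\max_j\|H_j\|\le C$. Its size is at most $2^{dN+n/2}$. Almost surely, for large $n$ the actual signs are among these choices. Then
\[
\Big\|\sum_iB_i\otimes H_i\Big\|\ge\sum_i\tr H_i^2=d,\qquad\text{whereas}\qquad\Big\|\sum_iB_i\otimes s_i\Big\|\le2C\sqrt{dC_q}.
\]
So, for large $d$, \eqref{ratio} can fail with $\log\log D_n=O(q_n\log(n/q_n))$. Our condition $\log\log D_n\le q_n/40$ has the right order when $q_n\asymp n$. In general it is within a factor $O(\log n)$ of this obstruction.

Finally, for odd $q_n\to\infty$ with $\lambda=0$ we have determined the limiting spectrum of one Hamiltonian. We have not determined the limiting norms of polynomials in several of them.

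\end{document}
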